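\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ovl}[1]{\overline{#1}}
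\newcommand{\rbar}{\overline{r}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ord}{ord}

\title{Multiplicities of quaternionic Serre weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a quaternion algebra over a totally real field $F$, ramified at a place $v$ above $p$, and let $\rbar$ be a modular mod $p$ Galois representation. Under the Taylor--Wiles hypothesis and the bound $p\geq 2e(F_v/\Q_p)+5$, we compute the multiplicity at minimal level of every Serre weight of $\rbar$ for $B$. No condition is imposed on $\rbar$ at $v$. The multiplicity is the dimension of the space of sections of an explicit line bundle on a Kisin variety. In the cases known before, where $F_v=\Q_p$ or where $F_v$ is unramified and $\rbar$ is generic, it equals one. We find that this fails in general: if $\rbar$ is unramified at $v$, then some weight has multiplicity $[F_v:\Q_p]$. The main new ingredient is a characterization of the patched module by its self-duality together with a depth property coming from Dieudonn\'e modules of Shimura curves.
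\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field, and let $B$ be a quaternion algebra over $F$ which splits at no more than one infinite place. Suppose that $B$ ramifies at a place $v$ above $p$. In this introduction we take $v$ to be the only place above $p$. Write $K=F_v$, with ramification index $e$ and residue field $\F_q$, $q=p^f$. The irreducible mod $p$ representations of $\cO_{B_v}^\times$ are the characters $\chi$ of $\F_{q^2}^\times$. Given a modular representation $\rbar:G_F\to\GL_2(\F)$, let $\mu(\chi)$ be the multiplicity of $\rbar$ in the $\chi$-part of the mod $p$ cohomology of the Shimura curve or Shimura set of $B$, at minimal level away from $p$ (see \S\ref{sec:global}). If $\mu(\chi)\neq0$, then $\chi$ is called a \emph{quaternionic Serre weight} of $\rbar$.

The set of weights was studied in \cite{Kh,GS,CW}, and it is determined by the existence of suitable lifts of $\rhobar=\rbar|_{G_K}$ (see \cite{BD}). Less is known about the numbers $\mu(\chi)$. The effect on multiplicities of a prime of the discriminant \emph{not} dividing $p$ was discovered by Ribet \cite{RiMult} and determined in general by Manning \cite{Man}. At a prime dividing $p$, the existing results all assert that $\mu(\chi)\leq1$. They are due to Hu--Wang \cite{HW} for $K=\Q_p$ and generic $\rhobar$, to Bao \cite{Bao} for $F=\Q$, and to Dotto--Le Hung \cite{DL} for unramified $K$ and generic $\rhobar$. For $K=\Q_p$, this underlies the expectation that the categorical $p$-adic Langlands correspondence attaches a line bundle to $\chi$ (\cite[\S7.5]{EGH}). These works leave open the non-generic representations when $K\neq\Q_p$, and all representations when $K$ is ramified.

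Suppose that $\chi\neq\chi^q$, and write $\chi^{1-q}=\iota^n$ for an embedding $\iota:\F_{q^2}\hookrightarrow\F$. For $j\in\Z/f$, let $\delta_j$ be the distance from $p^jn/(q^2-1)$ to the nearest integer, and put $s_j=\lfloor p\delta_j\rfloor$. In \S\ref{sec:defring} we describe the Kisin variety $\cK$ of $\rhobar$ and of the tame type attached to $\chi$. It is a subscheme of $(\bP^1)^{\Z/f}$ cut out by linear and bilinear equations, which are read off from the \'etale $\varphi$-module of $\rhobar$. We prove the following.

\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Suppose that $p\geq2e+5$ and that $\rbar$ satisfies the Taylor--Wiles hypothesis and the conditions away from $p$ in \S\ref{sec:global}. Let $\chi$ be a weight of $\rbar$. If $\chi=\chi^q$, then $\mu(\chi)=1$. Otherwise
\[
\mu(\chi)=\dim_\F H^0\bigl(\cK,\cO(s_0,\dots,s_{f-1})\bigr).
\]
\end{thm}

\noindent Here $\rhobar$ is arbitrary, and for unramified $K$ the bound on $p$ is $p\geq7$. Evaluating the formula gives the following.

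\begin{thm}[Corollary \ref{cor:values}]\label{intro:values}
Keep the hypotheses on $p$ and $\rbar$.
\begin{enumerate}
\item A weight has multiplicity one if $K=\Q_p$, or if $s_j>e$ for all $j$.
\item Suppose that $\rhobar$ is unramified. For each subset of $\Z/f$ of odd size $t$, with cyclic gaps $n_1,\dots,n_t$, there is a pair of weights $\chi,\chi^q$ of multiplicity $\prod_i(en_i)$. If $e=1$, these are all the weights.
\end{enumerate}
\end{thm}

\noindent Taking $t=1$ gives multiplicity $[K:\Q_p]$. We also show that the Hecke algebra is Gorenstein exactly when the multiplicity is one (Corollary \ref{cor:hecke}).

The proof uses Taylor--Wiles patching, which expresses $\mu(\chi)$ as the number of generators of a maximal Cohen--Macaulay module $M_\infty$ of rank one. Its base ring $R$ is formally smooth over a potentially Barsotti--Tate deformation ring. Manning \cite{Man} observed that self-duality makes such a module a square root of the canonical class, and Dotto--Le Hung \cite{DL} adapted his method to generic weights at $p$. Kansal--Savoie \cite{KS} proposed a similar characterization of the sheaves attached to Serre weights of $\GL_2$.

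Without genericity, self-duality does not determine the module. For instance, the ring $W(\F)[\![x,y]\!]/(xy-p^2)$ occurs already for $K=\Q_p$ (\cite{LMM}), and both the free module and the ideal $(x,p)$ are self-dual. We therefore prove a second property of $M_\infty$. By $p$-adic uniformization, the Taylor--Wiles diamond operators freely permute the components of positive genus in the stable reduction of the Shimura curve. It follows that certain rank one quotients of $M_\infty^2$, defined by the descent datum on Kisin modules, are again maximal Cohen--Macaulay. (The possibility of using a semistable model for multiplicity questions at this level is mentioned in the introduction of \cite{DL}.) This forces $M_\infty$ to be free at the surface singularities of $R$. We then propagate the information along the intersections of the components of the special fiber of Kisin's resolution of $R$, and conclude by purity. The definite case is reduced to the case of curves by Ribet's level raising.

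We use a linear model for Kisin's resolution. For unramified $K$, Kisin varieties were embedded in $(\bP^1)^f$ in \cite{CDM}. Le Hung--M\'ezard--Morra \cite{LMM} studied the resolution by comparing Kisin modules with lattices without descent data and by using Koszul complexes; see also \cite{KS} and, for ordinary rings, \cite{Sn}. We follow this approach, but we prove everything that we need, since we allow $K$ to be ramified and since our conclusions differ from \cite{LMM} on one point (Remark \ref{rmk:example}).

In \S\ref{sec:model}, we compute the cohomology of line bundles on the linear model. In \S\ref{sec:defring}, we relate the model to deformation rings. In \S\ref{sec:rigid}, we prove the characterization of the patched module in terms of commutative algebra. In \S\ref{sec:global}, we verify its hypotheses and deduce the theorems above.

\subsection{Notation}

Let $\F$ be a sufficiently large finite field of characteristic $p\geq7$, and let $\cO=W(\F)$. It matters in \S\ref{sec:rigid} that $p$ is a uniformizer of $\cO$. We write $[\,\cdot\,]$ for Teichm\"uller lifts, taken coefficientwise for matrices of power series.

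The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$. A two-dimensional representation is \emph{potentially Barsotti--Tate} if it is potentially crystalline with Hodge--Tate weights $\{0,1\}$ at every embedding. A torsion representation is \emph{flat} if its twist by $\varepsilon$ comes from a finite flat group scheme. All deformation rings are framed.

On a product $(\bP^1)^\cJ$, we write $\ell_j$ for the tautological line of the $j$-th factor and $\cO(\lambda)$ for the line bundle of multidegree $\lambda\in\Z^\cJ$. The standard basis of $\Z^\cJ$ is $(\one_j)_j$, and $\lambda\geq0$ means that all $\lambda_j\geq0$. We denote the Koszul complex of a section $\sigma$ of a vector bundle by $\Kos(\sigma)$.

\section{Line bundles on a linear model}\label{sec:model}

Let $\cJ$ be a finite set with a permutation $j\mapsto j+1$, and let $T\subset\cJ$ be a subset meeting every cycle. For each $j$, fix an integer $s_j\geq0$ and an Eisenstein polynomial $E_j\in\cO[u]$ of degree $e_j$. Put
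\[
m_j=s_{j-1}\quad(j\notin T),\qquad m_j=s_{j-1}+1\quad(j\in T),
\]
and assume that $m_j+e_j\leq p-2$. Fix matrices $\ovl A_j\in\Mat_2(\F[\![u]\!])$ such that $\det\ovl A_j$ has valuation $m_j+e_j$. Let $\Lambda$ be a power series ring over $\cO$ whose variables include the entries of $2\times2$ matrices $Z_{j,n}$ for $j\in\cJ$ and $0\leq n<p$. Set
\[
A_j=[\ovl A_j]+\sum_{n<p}Z_{j,n}u^n=\sum_{n\geq0}A_{j,n}u^n.
\]
Let $P=(\bP^1)^\cJ$, and let $Y\subset P_\Lambda$ be defined by the following conditions for all $j$:
\begin{gather}
A_{j,n}\ell_{j-1}=0\quad\text{for }n<m_j,\label{eq:1}\\
A_{j,m_j}\ell_{j-1}\subset\ell_j\quad\text{if }j\notin T,\qquad
\im A_{j,0}\subset\ell_j\quad\text{if }j\in T,\label{eq:2}\\
u^{m_j}E_j\text{ divides }\det A_j.\label{eq:3}
\end{gather}
Let $\cK\subset P_\F$ be the fiber of $Y$ over the closed point of $\Spec\Lambda$. It is defined by \eqref{eq:1} and \eqref{eq:2} for the $\ovl A_j$. We assume in this section that $\cK$ is nonempty. Let $R$ be the image of $\Lambda$ in $H^0(Y,\cO_Y)$, and let $\cL=\cO((s_j)_j)$.

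Locally on $P$, choose bases whose first vectors span the lines $\ell_j$. Then \eqref{eq:1} and \eqref{eq:2} say that
\begin{equation}\label{eq:shape}
A_j=\begin{pmatrix}u^{m_j}a_j&b_j\\u^{m_j+1}c_j&d_j\end{pmatrix}\ (j\notin T),\qquad
A_j=\begin{pmatrix}u^{m_j}b_j&a_j\\u^{m_j}d_j&uc_j\end{pmatrix}\ (j\in T)
\end{equation}
for power series $a_j,b_j,c_j,d_j$. On $Y$, the series $a_jd_j-ub_jc_j$ is $E_j$ times a unit. Hence $x_j:=a_j(0)$ and $y_j:=d_j(0)$ satisfy $x_jy_j=p\cdot(\text{unit})$.

The scheme $Y$ is the zero scheme of a section $\sigma$ of $\cV=\bigoplus_j(\cV_j\oplus\cO^{e_j})$, where
\[
\cV_j=\cO(\one_{j-1})^{2s_{j-1}}\oplus
\begin{cases}\cO(\one_{j-1}+\one_j)&j\notin T,\\ \cQ_j&j\in T,\end{cases}
\]
and $\cQ_j=\Hom(\cO^2,\cO^2)/\Hom(\cO^2/\ell_{j-1},\ell_j)$. The $e_j$ functions are the coefficients of the remainder modulo $E_j$ of the integral part of $u^{-m_j}\det A_j$. There is an exact sequence
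\begin{equation}\label{eq:Q}
0\to\cO(\one_j-\one_{j-1})\to\cQ_j\to\cO(\one_{j-1})^2\to0.
\end{equation}
We call the irreducible components of $Y\otimes_\cO\F$ the \emph{vertical components}.

\begin{lemma}\label{lemma:local}
\leavevmode
\begin{enumerate}
\item The section $\sigma$ is regular. The scheme $Y$ is $\cO$-flat, and it is regular on its generic fiber and at all points of codimension at most two. In particular, it is a normal local complete intersection.
\item At the generic point of a vertical component, exactly one of $x_j,y_j$ vanishes, and $b_j(0)c_j(0)\neq0$.
\item For $j\neq k$, the locus $x_j=y_j=x_k=y_k=0$ has codimension at least three. Through a point of codimension three on it pass exactly four vertical components, one for each choice of one of $x_j,y_j$ and one of $x_k,y_k$. If a rational function has even order along all other prime divisors through this point, then the sum of its orders along these four is even.
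\end{enumerate}
\end{lemma}
\begin{proof}
The map from $\Spec\Lambda$ to the affine space on its variables is regular, so we may compute on the latter. There \eqref{eq:1} and \eqref{eq:2} define an affine bundle over $P$. The coefficients of degree less than $e_j$ of $a_j,b_j,c_j,d_j$, for all $j$, are part of a system of coordinates on it.

We drop the index $j$. Modulo $p$, condition \eqref{eq:3} defines the scheme
\[
\Xi_e:\quad ad\equiv ubc\pmod{u^e}.
\]
Where $a(0)$ or $d(0)$ is invertible we can solve for $d$ or $a$. So there $\Xi_e$ is smooth of codimension $e$, and $b(0),c(0)$ remain coordinates. Writing $a=ua'$ and $d=ud'$, the locus $a(0)=d(0)=0$ becomes $bc\equiv ua'd'\pmod{u^{e-1}}$. This is a copy of $\Xi_{e-1}$ in a subspace of codimension two. By induction, $\Xi_e$ has pure codimension $e$, this locus has codimension one in $\Xi_e$, and its sublocus $b(0)=c(0)=0$ has codimension at least two in $\Xi_e$. Where $b(0)$ or $c(0)$ is invertible, solving for $c$ or $b$ shows that $\Xi_e$ is smooth over the node $xy=0$.

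This proves (2), the regularity of $\sigma$, flatness, and the first two assertions of (3). If a point of codimension two in $Y$ is singular in $Y\otimes\F$, then its maximal ideal in $Y\otimes\F$ is $(x_j,y_j)$ for some $j$. Since $p\in(x_jy_j)$, the point is regular in $Y$. On the generic fiber, $a,b,c,d$ cannot all vanish at a root of $E$, because $ad-ubc$ has a simple zero there. The Jacobian criterion then finishes the proof of (1).

At a point as in (3), the maximal ideal is $(x_j,y_j,x_k,y_k)$, and $x_jy_j$ is a unit multiple of $x_ky_k$. So the blowup of the local ring at its maximal ideal is regular, with exceptional divisor $\bP^1\times\bP^1$. Restrict divisors to this quadric and take the difference of their two degrees. This homomorphism kills principal divisors and the exceptional divisor. It takes the values $\pm1$ on the strict transforms of the four components, since each meets the quadric in a line. The last assertion follows.
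\end{proof}

Call a vector bundle on a product of projective lines \emph{admissible} if it has a filtration whose graded pieces are line bundles of the following two kinds:
\begin{itemize}
\item $\cO(\gamma)$, where the positive entries of $\gamma$ have sum at most one;
\item $\cO(\one_j+\one_k)$, where the pairs $\{j,k\}$ that occur are the distinct edges of a forest.
\end{itemize}
The bundle $\cV$ is admissible, by \eqref{eq:Q} and because $T$ meets every cycle.

\begin{lemma}\label{lemma:vanish}
Let $\cV'$ be admissible, and let $\lambda\geq0$. Then $H^n(\bigwedge^i\cV'^\vee\otimes\cO(\lambda))=0$ for $n\geq i\geq1$. Consequently, for every section $\sigma'$ of $\cV'$:
\begin{enumerate}
\item $\bH^n(\Kos(\sigma')(\lambda))=0$ for $n>0$;
\item $H^0(\cO(\lambda))\to\bH^0(\Kos(\sigma')(\lambda))$ is surjective;
\item $\bH^0(\Kos(\sigma')(\lambda))$ is unchanged if we remove a direct summand of $\cV'$ in which $\sigma'$ has component zero.
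\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be the sum of the degrees of $i$ of the graded pieces, and let $C$ be the set of $j$ with $\lambda_j-\gamma_j\leq-2$. The cohomology of $\cO(\lambda-\gamma)$ is concentrated in degree $\#C$. If $C$ is nonempty, then at most $\#C-1$ edges lie inside $C$, so
\[
2\,\#C\leq\sum_{j\in C}\gamma_j\leq i+\#C-1.
\]
Thus $\#C<i$ in all cases. The consequences follow because the terms $\bigwedge^i\cV'^\vee$ with $i\geq1$ contribute only to negative degrees.
\end{proof}

\begin{lemma}\label{lemma:fiber}
Let $\ovl\sigma$ be the restriction of $\sigma$ to $P_\F$. For $\lambda\geq0$, the natural map
\[
\bH^0(P_\F,\Kos(\ovl\sigma)(\lambda))\to H^0(\cK,\cO(\lambda))
\]
is bijective. Moreover, $\cK$ is geometrically connected and $H^1(\cK_{\ovl\F},\Z/2)=0$.
\end{lemma}
\begin{proof}
Two operations change neither side of the map. The first is adding or removing a summand with zero section, provided that the bundle stays admissible. The second applies to a summand $\cO(\one_j)$ with nonzero section. We remove it and restrict everything to the zero locus of that section, which is a product of fewer projective lines.

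For $j\in T$, the bundle $\cQ_j$ is a subbundle of
\[
\Hom(\ell_{j-1},\cO^2)\oplus\Hom(\cO^2,\cO^2/\ell_j)=\cO(\one_{j-1})^2\oplus\cO(\one_j)^2.
\]
Add the latter bundle with the zero section. After a unipotent automorphism of the direct sum, its section is the image of the section of $\cQ_j$. Now apply the second operation as long as possible. Since $\cK\neq\emptyset$, all constants and linear forms that remain are zero. Hence so are the sections of the $\cQ_j$. Removing the zero sections leaves nonzero bilinear forms indexed by the edges of a forest.

We prove bijectivity for every system of constants, linear forms, and bilinear forms indexed by a forest, by induction on the number of factors. If a nonzero constant occurs, both sides vanish. By the two operations, we may therefore assume that only nonzero bilinear forms occur. There is nothing to prove if the forest has no edges. Otherwise, let $j$ be a leaf with neighbor $k$ and form $\beta$. Let $\mathrm{pr}$ be the projection forgetting $\ell_j$, and let $\cK'$ be the zero scheme of the other forms in its target.

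If $\beta$ has rank two, then $\mathrm{pr}$ is an isomorphism on the zero locus of $\beta$, and we conclude by induction. If $\beta$ has rank one, then it is the product of a linear form $\alpha$ in $\ell_k$ and a linear form in $\ell_j$. In this case
\begin{align*}
R\mathrm{pr}_*\bigl(\Kos(\beta)(\lambda_j\one_j)\bigr)&\cong\cO\oplus\Kos(\alpha)^{\lambda_j},\\
\mathrm{pr}_*\cO_\cK(\lambda_j\one_j)&\cong\cO_{\cK'}\oplus\cO_{\cK'\cap\{\alpha=0\}}^{\lambda_j},
\end{align*}
compatibly. The second formula holds because the ideal of $\cK$ in $\cK'\times\bP^1$ is the external product of the ideal generated by $\alpha$ with $\cO(-1)$. Again we conclude by induction.

In both cases $\cK\to\cK'$ is surjective, and each fiber is a point or a projective line. Removing leaves one at a time gives the last assertion, by proper base change.
\end{proof}

\begin{prop}\label{prop:model}
The ring $R=H^0(Y,\cO_Y)$ is a normal Cohen--Macaulay domain, and $Y\to\Spec R$ is an isomorphism after inverting $p$. We have $\omega_Y\cong\cL^2$ and $\omega_R\cong H^0(Y,\cL^2)$, and $H^0(Y,\cL)$ is maximal Cohen--Macaulay. For $\lambda\geq0$, the higher cohomology of $\cO_Y(\lambda)$ vanishes, and
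\[
H^0(Y,\cO(\lambda))\otimes_R\F\cong H^0(\cK,\cO(\lambda)).
\]
This space is a quotient of $H^0(P_\F,\cO(\lambda))$.
\end{prop}
\begin{proof}
By Lemma \ref{lemma:local}, $\Kos(\sigma)$ resolves $\cO_Y$. Lemmas \ref{lemma:vanish} and \ref{lemma:fiber} and base change give the assertions about $\cO(\lambda)$, and show that $\Lambda$ surjects onto $H^0(Y,\cO_Y)$. So $Y$ is connected and normal, and $R$ is a normal domain.

After inverting $p$, all $x_j$ are invertible. Then $\ell_j=\im A_{j,0}$ for $j\in T$ and $\ell_j=A_{j,m_j}\ell_{j-1}$ for $j\notin T$. Hence $Y[1/p]\to\Spec R[1/p]$ is a proper monomorphism, and thus an isomorphism.

For every $j$ we have $\det\cV_j=\cO((2s_{j-1}+1)\one_{j-1}+\one_j)$, so adjunction gives $\omega_Y\cong\cL^2$. Grothendieck duality over $\Lambda$ exchanges $R\Gamma(Y,\cO_Y)$ with $R\Gamma(Y,\cL^2)$ and preserves $R\Gamma(Y,\cL)$. All three are concentrated in degree zero, which gives the remaining assertions.
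\end{proof}

\section{Cuspidal Barsotti--Tate deformation rings}\label{sec:defring}

\subsection{Lattices in \'etale $\varphi$-modules}

Let $K/\Q_p$ be finite, with ramification index $e$ and residue field $\F_q$, $q=p^f$. Assume that $p\geq2e+5$. Fix a uniformizer $\varpi_K$ with Eisenstein polynomial $E(u)$, and let $K_\infty$ be obtained by adjoining compatible $p$-power roots of $\varpi_K$. Put $e'=q^2-1$. Let $K'$ be obtained by adjoining $\varpi_K^{1/e'}$ to the unramified quadratic extension of $K$.

Let $\cM(\rho)$ be the covariant \'etale $\varphi$-module, in the variable $u$, of a representation $\rho$ of $G_{K_\infty}$ over an $\cO$-algebra. It has components $\cM_j$ indexed by the embeddings $\F_q\hookrightarrow\F$. We label these by $\cJ=\Z/f$ so that $\varphi(\cM_{j-1})\subset\cM_j$. Let $E_j$ be the $j$-th component of $E$.

We recall two results. First, let $\cO'$ be the ring of integers of a finite extension of $\cO[1/p]$. By \cite[\S2.2]{Ki06}, the $\cO'$-lattices $\rho$ in representations of $G_K$ which are crystalline over $K'$ with weights in $\{0,1\}$ are equivalent to Kisin modules $\fM$ of height at most one over $(W(\F_{q^2})\otimes\cO')[\![u^{1/e'}]\!]$ with descent datum to $K$ (see \cite[\S2]{CEGS} for the definitions). The equivalence has the following properties.
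\begin{itemize}
\item The module $\fM$ is a lattice in the scalar extension of $\cM(\rho)$.
\item Inertia acts on $\fM/u^{1/e'}$ through the inertial type of $\rho$.
\item Up to duality and Frobenius twist, $\fM/u^{1/e'}$ is the Dieudonn\'e module of the special fiber of the $p$-divisible group over $\cO_{K'}$ with Tate module $\rho\otimes\varepsilon$.
\item If $\rho$ has rank two, then it is potentially Barsotti--Tate if and only if $\det\varphi$ is a unit multiple of $E$.
\end{itemize}
Second, restriction to $G_{K_\infty}$ is fully faithful on torsion representations of $G_K$ which are flat over $K'$. This follows from \cite[Theorem 3.4.3]{Br}, since $G_K=G_{K'}G_{K_\infty}$.

Fix a tame cuspidal type $\tau=\xi\oplus\xi^q$, with $\xi\neq\xi^q$. Choose $\gamma_j,\gamma_j'\in\frac1{e'}\Z$ such that inertia acts on $u^{-\gamma_j}$ and $u^{-\gamma_j'}$, in a component above $j$, by the two characters of $\tau$, and such that
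\[
0<\delta_j:=\gamma_j-\gamma_j'\leq\tfrac12.
\]
Multiplication by $p$ carries $\{\gamma_{j-1},\gamma'_{j-1}\}$ to $\{\gamma_j,\gamma'_j\}$ modulo $\Z$. Let $T$ be the set of $j$ for which it reverses the order. Since $\tau$ is cuspidal, $\#T$ is odd. Define integers $t_j$ and $m_j$ by
\begin{equation}\label{eq:gamma}
(p\gamma_{j-1},\,p\gamma'_{j-1})=(t_j+m_j,\,t_j)+
\begin{cases}(\gamma_j,\gamma_j')&j\notin T,\\(\gamma_j',\gamma_j)&j\in T.\end{cases}
\end{equation}
Then $m_j=p\delta_{j-1}-\delta_j$ for $j\notin T$ and $m_j=p\delta_{j-1}+\delta_j$ for $j\in T$. So $m_j$ is as in \S\ref{sec:model} with $s_j=\lfloor p\delta_j\rfloor$, and $m_j+e\leq\frac{p+1}2+e\leq p-2$.

Consider an \'etale $\varphi$-module of any rank over a complete local Noetherian $\cO$-algebra $S$ with finite residue field. A family of free $S[\![u]\!]$-lattices $W_j\subset\cM_j$ will be called a \emph{small lattice} if the matrices $A_j$ of $u^{-t_j}\varphi:\varphi^*W_{j-1}\to W_j$ are integral and their reductions $\ovl A_j$ modulo $\fm_S$ are such that $u^{p-2}\ovl A_j^{-1}$ is integral.

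\begin{lemma}\label{lemma:unique}
An \'etale $\varphi$-module contains at most one small lattice.
\end{lemma}
\begin{proof}
We may assume that $S$ is Artinian. The transition matrices between two small lattices satisfy $g_jA_j=A_j'\varphi(g_{j-1})$. By induction on the length of $S$, they are integral modulo an ideal killed by $\fm_S$. If $h_j$ is the polar part of $g_j$, then $\ovl A_j'\varphi(h_{j-1})-h_j\ovl A_j$ is integral. If the largest order of a pole of the $h_j$ were $n\geq1$, we would get $pn\leq n+p-2$, which is false. So the $g_j$ are integral, and by symmetry so are their inverses.
\end{proof}

\begin{lemma}\label{lemma:dictionary}
Let $\fM$ be a Kisin module of height at most one over $\cO'$, of type $\tau^{\oplus r}$, with \'etale $\varphi$-module $\cM$. Put
\[
W_j=\cM_j\cap u^{\gamma_j'}\fM_j,\qquad W_j^+=\cM_j\cap u^{\gamma_j}\fM_j,
\]
where $\fM_j$ is a component of $\fM$ above $j$.
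\begin{enumerate}
\item The lattice $W$ is small, $uW_j\subset W_j^+\subset W_j$, and $W_j/W_j^+$ is naturally one of the two inertial eigenspaces of $\fM_j/u^{1/e'}$.
\item Let $r=1$ and $\ell_j=W_j^+/uW_j$. Then $\fM\mapsto(W,\ell)$ is a bijection from the Kisin modules of type $\tau$ in $\cM$ with $\det\varphi$ a unit multiple of $E$, to the pairs satisfying \eqref{eq:1} and \eqref{eq:2} with $\det A_j$ a unit multiple of $u^{m_j}E_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
A basis of inertial eigenvectors of $\fM_j$ has the form $(u^{-\gamma_j}\mathfrak e_j,u^{-\gamma_j'}\mathfrak e_j')$, where $\mathfrak e_j$ and $\mathfrak e_j'$ are $r$-tuples in $\cM_j$. Then $W_j=\langle\mathfrak e_j,\mathfrak e_j'\rangle$ and $W_j^+=\langle\mathfrak e_j,u\mathfrak e_j'\rangle$. Conversely, $\fM_j$ is spanned by $u^{-\gamma_j'}W_j$ and $u^{-\gamma_j}W_j^+$.

Write $A_j$ in the form \eqref{eq:shape}, with $r\times r$ blocks of Laurent series. By \eqref{eq:gamma}, the matrix of $\varphi$ on $\fM$ is
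\[
C_j=\begin{pmatrix}a_j&u^{\delta_j}b_j\\u^{1-\delta_j}c_j&d_j\end{pmatrix},
\]
with the two columns exchanged if $j\in T$. It is integral if and only if $a_j,b_j,c_j,d_j$ are. If $E_jC_j^{-1}$ is integral, then so is $u^{m_j+\delta_j}E_jA_j^{-1}$. Hence so is $u^{m_j}E_jA_j^{-1}$, which involves only integral powers of $u$. Finally, $\det A_j=\pm u^{m_j}\det C_j$ when $r=1$.
\end{proof}

\subsection{Deformation rings}

Let $\rhobar:G_K\to\GL_2(\F)$ be continuous. Let $R^\tau$ be the reduced $\cO$-flat quotient of its lifting ring whose points are the potentially Barsotti--Tate lifts of type $\tau$.

\begin{defn}
Suppose that $\cM(\rhobar)$ has a small lattice $\ovl W$ such that $\det\ovl A_j$ has valuation $m_j+e$ for all $j$. The \emph{Kisin variety} $\cK(\rhobar,\tau)\subset(\bP^1_\F)^{\Z/f}$ is the subscheme defined by \eqref{eq:1} and \eqref{eq:2} for the matrices $\ovl A_j$. If there is no such lattice, it is empty. We put
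\[
\mu(\rhobar,\tau)=\dim_\F H^0(\cK(\rhobar,\tau),\cL).
\]
\end{defn}

As in \cite[\S7.4]{EGS} and \cite[Theorem 3.6]{Le}, we identify $R^\tau$ inside the lifting space of $\rhobar|_{G_{K_\infty}}$. Lemma \ref{lemma:unique} plays the role of the estimate on poles in the latter reference.

\begin{prop}\label{prop:defring}
Suppose that $\rhobar$ is flat over $K'$; this holds if $R^\tau\neq0$ or if $\rhobar$ is unramified. Then $R^\tau\neq0$ if and only if $\cK(\rhobar,\tau)\neq\emptyset$. In that case:
\begin{enumerate}
\item The universal \'etale $\varphi$-module over $R^\tau$ has a small lattice $W$. There are lines $\ell_j\subset(W_j/u)[1/p]$ which specialize to those of Lemma \ref{lemma:dictionary} at every point.
\item A power series ring over $R^\tau$ is isomorphic to a ring $R$ attached to $(\ovl A_j)_j$ in \S\ref{sec:model}, compatibly with the lines $\ell_j$.
\end{enumerate}
Assertions $(1)$ and $(2)$ also hold for nonzero quotients with fixed determinant. They hold for completed tensor products of such rings, with $\cJ$ the disjoint union of the index sets and $\cK$ the product of the Kisin varieties.
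\end{prop}
\begin{proof}
If $R^\tau\neq0$, then reducing the data of Lemma \ref{lemma:dictionary} gives a point of $\cK(\rhobar,\tau)$. The reduced lattice is defined over $\F$ by Lemma \ref{lemma:unique}.

Suppose now that $\cK(\rhobar,\tau)\neq\emptyset$. Let $\mathcal D$ be the functor of lifts of $\rhobar|_{G_{K_\infty}}$ that have a small lattice satisfying \eqref{eq:3}. By Lemma \ref{lemma:unique}, these lattices glue over fiber products of Artinian rings. So $\mathcal D$ is pro-represented by a quotient $R_1$ of the lifting ring of $\rhobar|_{G_{K_\infty}}$. Take the variables of $\Lambda$ to be the entries of the $Z_{j,n}$ and four variables for a basis of the Galois representation. Let $\Lambda_1$ be the quotient of $\Lambda$ defined by \eqref{eq:3}.

We claim that $\Spf\Lambda_1\to\mathcal D$ is formally smooth. Given a small extension with kernel $I$, lift the bases of the $W_j$ arbitrarily. In degrees at least $p$, the resulting matrices differ from $[\ovl A_j]$ by some $B_j\in I\otimes u^p\Mat_2(\F[\![u]\!])$. The change of basis $1+X_j$ removes this difference if
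\[
X_j=\ovl A_j\varphi(X_{j-1})\ovl A_j^{-1}+B_j\ovl A_j^{-1}.
\]
The operator on the right raises $u$-adic valuations on $I\otimes u\Mat_2(\F[\![u]\!])$, so a solution exists. The four remaining variables adjust the framing. This proves the claim. Hence $R_1$ is Noetherian and $\Lambda_1$ is a power series ring over it.

Since $m_j<p$, conditions \eqref{eq:1} and \eqref{eq:2} do not depend on the bases. So $Y$ descends to $R_1$, and $R$ is a power series ring over a quotient $R_2$ of $R_1$. By Proposition \ref{prop:model}, $R_2$ is reduced and $\cO$-flat, and the lines $\ell_j$ are defined over $R_2[1/p]$. By Lemma \ref{lemma:dictionary}, the $\cO'$-points of $R_2$ are the lifts which extend to potentially Barsotti--Tate representations of $G_K$ of type $\tau$. By full faithfulness, these extensions lift $\rhobar$. Full faithfulness applied to tangent vectors also shows that $R^\tau$ is a quotient of the lifting ring of $\rhobar|_{G_{K_\infty}}$. Thus $R^\tau$ and $R_2$ are reduced flat Noetherian quotients with the same points, and they coincide.

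Unramified twisting identifies $R^\tau$ with a power series ring over its fixed determinant quotient. It tensors $W$ with a lattice of rank one, which does not affect the lines. For finitely many fields, we apply the same argument to tuples of lifts.
\end{proof}

\begin{prop}\label{prop:values}
\leavevmode
\begin{enumerate}
\item If $\cK(\rhobar,\tau)\neq\emptyset$, then $1\leq\mu(\rhobar,\tau)\leq\prod_{j:\,m_{j+1}\leq e}(s_j+1)$. In particular, $\mu(\rhobar,\tau)=1$ if $K=\Q_p$ or if all $s_j>e$.
\item Suppose that $\rhobar$ is unramified. For each $T\subset\Z/f$ of odd size, with cyclic gaps $n_1,\dots,n_t$, there is a cuspidal type $\tau_T$ with $\mu(\rhobar,\tau_T)=\prod_i(en_i)$. These types are distinct. If $e=1$, then $\cK(\rhobar,\tau)$ is empty for all other tame cuspidal types.
\end{enumerate}
\end{prop}
\begin{proof}
If $m_{j+1}>e$, then $\ovl A_{j+1}\not\equiv0\pmod{u^{m_{j+1}}}$, by the valuation of its determinant. So \eqref{eq:1} makes $\ell_j$ constant on $\cK$. The bounds follow since $\cL$ is globally generated and $H^0(P_\F,\cL)$ surjects onto $H^0(\cK,\cL)$. If $K=\Q_p$, then $m_0=s_0+1$, so the product is $1$.

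For (2), put $m_j=e$ and $t_j=-e$. The linear system \eqref{eq:gamma} has a unique solution, which lies in $\frac1{e'}\Z$. It satisfies $p\delta_{j-1}=e\pm\delta_j$, whence $0<\delta_j\leq e/(p-1)<\frac12$. As $\#T$ is odd, it defines a cuspidal type $\tau_T$, and $\tau_T$ determines $T$.

Let $W^{\mathrm{ur}}\subset\cM(\rhobar)$ be the lattice on which the linearization of $\varphi$ is bijective. It is small, with $\ovl A_j=u^eg_j$ and $g_j$ invertible. The equations of $\cK$ reduce to $\ell_j=g_j(0)\ell_{j-1}$ for $j\notin T$. So $\cK$ is a product of $t$ projective lines, one for each gap. We have $s_j=e-1$ if $j+1\in T$ and $s_j=e$ otherwise. Hence $\cL$ has degree $en_i-1$ on the $i$-th line.

Finally, let $e=1$ and suppose that $\cK(\rhobar,\tau)\neq\emptyset$. Let $\nu_j\geq0$ be the difference of the exponents of the elementary divisors of $\ovl W_j$ relative to $W_j^{\mathrm{ur}}$. Then $p\nu_{j-1}-\nu_j\leq p-2$, so all $\nu_j$ vanish. After translating the pairs $(\gamma_j,\gamma_j')$ by integers, we have $\ovl W=W^{\mathrm{ur}}$. Now the determinant gives $-2t_j=m_j+1$, and \eqref{eq:1} gives $-t_j\geq m_j$. Thus $m_j=-t_j=1$.
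\end{proof}

\begin{rmk}\label{rmk:example}
Take $K=\Q_{p^2}$, $E=u+p$, $\rhobar$ unramified, and $T=\{0\}$. Then $\cK=\bP^1$ and $\cL=\cO(1)$, so $\omega_{R^\tau}$ needs three generators.

One can also see this directly. By Weierstrass preparation, $A_j=G_j(u+X_j)$ with $G_j$ invertible and $X_j$ constant. Identify $\ell_0$ and $\ell_1$ with a single line $\ell$ by means of $G_1(0)$, and put $g=G_0(0)$ and $X'=gX_0$. The equations of $Y$ become
\[
X_1\ell=X'\ell=0,\qquad\operatorname{tr}X_1=p,\qquad\operatorname{tr}X'=0,\qquad\operatorname{tr}(g^{-1}X')=p.
\]
If Frobenius has distinct eigenvalues on $\rhobar$, we can diagonalize $g$ and rescale $X'$. Then $R$ is a power series ring over the quotient of $\cO[\![z_1,\dots,z_5]\!]$ by the $2\times2$ minors of
\[
\begin{pmatrix}z_1&z_3&p&z_5\\z_2&p-z_1&z_4&-p\end{pmatrix}.
\]
This is a determinantal ring of codimension three and Cohen--Macaulay type three. The example is incompatible with the Gorenstein assertion in \cite[Theorem 1.1.1]{LMM}, which we do not use. Irreducible components of the reduced Emerton--Gee stack that are not Gorenstein were found in \cite{KS}.
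\end{rmk}

\section{Self-dual modules and their generators}\label{sec:rigid}

We return to the setting of \S\ref{sec:model}. By Proposition \ref{prop:model}, we may regard $\ell_j$ as a direct summand of $R[1/p]^2$. For a finite $R$-module $M$ without $p$-torsion, define
\[
N_j(M)=\im\bigl(M^2\to M\otimes_R(R[1/p]^2/\ell_j)\bigr).
\]
The aim of this section is to characterize $H^0(Y,\cL)$ by self-duality and the depth of these modules.

We first determine which vertical components are contracted. For a vertical component $Z$, let $I(Z)$ be the set of $j$ such that $s_j=0$ and the following two functions vanish on $Z$:
\begin{itemize}
\item $x_j$;
\item $x_{j+1}$ if $j+1\in T$, and $y_{j+1}$ if $j+1\notin T$.
\end{itemize}

\begin{lemma}\label{lemma:contract}
Let $z\in\Spec R$ be the image of the generic point of $Z$. On the fiber $Z_z$, the lines $\ell_j$ with $j\notin I(Z)$ are constant, and the other lines give an isomorphism $Z_z\cong(\bP^1_{\kappa(z)})^{I(Z)}$. In particular, $\dim R_z=1+\#I(Z)$.
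\end{lemma}
\begin{proof}
Let $j\notin I(Z)$. We claim that, at the generic point of $Z$, the line $\ell_j$ is defined over $\kappa(z)$. We use \eqref{eq:shape} and Lemma \ref{lemma:local}(2).

If $s_j\geq1$, then $\ell_j$ is the kernel of $A_{j+1,0}$ when $j+1\notin T$, and of $A_{j+1,1}$ when $j+1\in T$. If $s_j=0$ and the second function above does not vanish, then $\ell_j=\ker A_{j+1,0}$. In the remaining case $x_j\neq0$. Then $\ell_j=\im A_{j,0}$ if $j\in T$ or $j-1\in I(Z)$, and otherwise $\ell_j=A_{j,m_j}\ell_{j-1}$ with $j-1\notin I(Z)$. Since $T$ meets every cycle, the claim follows by induction.

Now let $j\in I(Z)$. The vanishing of $x_j$ says that $A_{j,m_j}\ell_{j-1}=0$ if $j\notin T$, and that $A_{j,0}=0$ if $j\in T$. The other two conditions say that $m_{j+1}=0$ and $\im A_{j+1,0}\subset\ell_{j+1}$ if $j+1\notin T$, and that $m_{j+1}=1$ and $A_{j+1,0}=0$ if $j+1\in T$. Moreover, $j$ and $j+1$ can both lie in $I(Z)$ only if $j+1\in T$. So \eqref{eq:1} and \eqref{eq:2} continue to hold when the lines indexed by $I(Z)$ move freely and the others stay fixed.

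We obtain a copy of $(\bP^1)^{I(Z)}$ in the fiber of $Y$ over $z$. It is irreducible, lies in $Y\otimes\F$, and contains the generic point of $Z$. Hence it is $Z_z$. The last assertion is the dimension formula.
\end{proof}

\begin{lemma}\label{lemma:surface}
Suppose that $I(Z)=\{j\}$, and put $\widetilde Y=Y\otimes_RR_z$. Then $\cL$ is trivial on $\widetilde Y$. If $M$ and $N_j(M)$ are reflexive $R$-modules of rank one, then $M_z$ is free.
\end{lemma}
\begin{proof}
By Lemmas \ref{lemma:local} and \ref{lemma:contract} and Proposition \ref{prop:model}, $\widetilde Y$ is a resolution of the two-dimensional normal local ring $R_z$, and $H^1(\widetilde Y,\cO)=0$. In this situation, \cite[Theorem 12.1]{Lip} says that a line bundle is trivial if it has degree zero on every exceptional curve, and is globally generated if all these degrees are nonnegative.

Every exceptional curve is $Z'_z$ for a vertical component $Z'$ with $I(Z')=\{j'\}$ for some $j'$. So it is a projective line over $\kappa(z)$ on which $\cL$ has degree $s_{j'}=0$. Thus $\cL$ and $\omega_Y$ are trivial on $\widetilde Y$. By adjunction, every exceptional curve has self-intersection $-2$.

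Let $\widetilde M$ be the line bundle on $\widetilde Y$ obtained as the double dual of the pullback of $M_z$. It is generated by $M_z$ away from finitely many points, so its degrees are nonnegative. If they are all zero, then $M_z=H^0(\widetilde Y,\widetilde M)$ is free.

Otherwise, consider $\cN=\widetilde M(\one_j)$, which is the line bundle obtained in the same way from $N_j(M)_z$. The bundle $\cO(\one_j)$ has nonnegative degrees, and degree one on $Z_z$. Let $C$ be a shortest chain of exceptional curves joining $Z_z$ to a curve on which $\widetilde M$ has positive degree. If $C$ is irreducible, then $\cN$ has degree at least two on it. If not, $\cN$ has positive degree on both ends of $C$. In either case $\cN(C)$ has nonnegative degree on all exceptional curves, so it is globally generated. Therefore
\[
H^0(\widetilde Y,\cN(C))\supsetneq H^0(\widetilde Y,\cN)\supset N_j(M)_z.
\]
These modules agree on the punctured spectrum of $R_z$. This contradicts the reflexivity of $N_j(M)$.
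\end{proof}

We can now prove the characterization.

\begin{thm}\label{thm:rigid}
Let $M$ be a maximal Cohen--Macaulay $R$-module of rank one such that $M\cong\Hom_R(M,\omega_R)$. Suppose that $N_j(M)$ is maximal Cohen--Macaulay for all $j$. Then $M\cong H^0(Y,\cL)$. In particular, $M\otimes_R\F\cong H^0(\cK,\cL)$.
\end{thm}
\begin{proof}
Choose nonzero rational sections $m$ of $M$ and $l$ of $\cL$. Since $\omega_R=H^0(Y,\cL^2)$, the duality pairing gives $\langle m,m\rangle=hl^2$ for a rational function $h\neq0$. The class of $h$ modulo squares does not depend on $m$ and $l$.

We claim that $h$ has even order along every prime divisor of $Y$. If the divisor lies over a prime of height one, we may take $m$ and $l$ to be local generators, and then $h$ is a unit. This covers the horizontal divisors and the vertical components with $I(Z)=\emptyset$. By Lemma \ref{lemma:surface}, the same argument applies when $\#I(Z)=1$.

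For the other components, let $\nu(j)$ be the least $n\geq1$ with $j+n\in T$, and induct on $\nu(Z)=\sum_{j\in I(Z)}\nu(j)$. Let $j$ and $k$ be distinct elements of $I(Z)$. One of $x_{j+1},y_{j+1}$ does not vanish on $Z$. Its zero locus on $Z_z$ is given by $A_{j+1,0}\ell_j=0$ if $j+1\notin T$, and by $A_{j+1,1}\ell_j\subset\ell_{j+1}$ if $j+1\in T$. This is a divisor of degree one in $\ell_j$ on a product of projective lines. So it meets the analogous divisor for $k$.

A generic point of the intersection has codimension three in $Y$, and $x_{j+1}$, $y_{j+1}$, $x_{k+1}$, $y_{k+1}$ all vanish there. The other three vertical components through it are obtained from $Z$ by exchanging the roles of $x$ and $y$ at the index $j+1$, at the index $k+1$, or at both. An exchange at $j+1$ removes $j$ from $I(Z)$. The only index that it can add is $j+1$, and only when $j+1\notin T$, in which case $\nu(j+1)=\nu(j)-1$. So the three components have smaller $\nu$, and $h$ has even order along them. By Lemma \ref{lemma:local}(3), $\ord_Zh$ is even. This proves the claim.

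Since $p$ is odd, the normalization of $Y$ in the algebra obtained by adjoining $\sqrt h$ is \'etale in codimension one. Regular local rings of dimension at least two and complete intersections of dimension at least three are pure \cite[X, Th\'eor\`eme 3.4]{SGA2}. By Lemma \ref{lemma:local}(1), the cover is therefore \'etale everywhere. Proper base change and Lemma \ref{lemma:fiber} give
\[
H^1(Y,\Z/2)=H^1(\cK,\Z/2)=H^1(\Spec\F,\Z/2).
\]
Hence $h=ch_1^2$ for some $c\in\cO^\times$ and some rational function $h_1$. The map $m\mapsto h_1l$ identifies $M$ with $H^0(Y,\cL)$ at every prime of height one. Both modules are reflexive, so it is an isomorphism. The last assertion follows from Proposition \ref{prop:model}.
\end{proof}

\section{Global results}\label{sec:global}

Let $F$ be totally real, and let $B$ be a quaternion algebra over $F$ which splits at no more than one infinite place. Let $\Sigma_p$ be the set of places above $p$ where $B$ ramifies, and suppose that it is nonempty. Let $\rbar:G_F\to\GL_2(\F)$ be modular. Write $\rhobar_w$ for its restriction to $G_{F_w}$ and $q_w$ for the norm of $w$. We assume the following.
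\begin{enumerate}
\item We have $p\geq2e(F_v/\Q_p)+5$ for all $v\in\Sigma_p$.
\item The restriction $\rbar|_{G_{F(\zeta_p)}}$ is absolutely irreducible.
\item If $w\nmid p$ splits $B$, $q_w\equiv-1\pmod p$, and $\rhobar_w$ is irreducible, then $\rhobar_w$ is irreducible on inertia.
\item If $w\nmid p$ ramifies in $B$, then $\rhobar_w$ is non-scalar and is a twist of an extension of $\ovl\varepsilon^{-1}$ by $1$.
\item If $w\mid p$ splits $B$, then there is a non-scalar tame principal series type $\tau_w$ for which the potentially Barsotti--Tate lifting ring of $\rhobar_w$ is nonzero and formally smooth.
\end{enumerate}
By (1), $\zeta_p+\zeta_p^{-1}\notin F$. So $B^\times/F^\times$ has no element of order $p$, and the same holds for every quaternion algebra over $F$.

We normalize the Galois representations of weight two automorphic representations of $B^\times$ so that they occur in $H^1$ of Shimura curves. They satisfy local-global compatibility by \cite{Car86,Sai}. We fix the determinant $[\ovl\varepsilon\det\rbar]\varepsilon^{-1}$ for all lifts. Let $\psi$ be the corresponding central character, which has order prime to $p$.

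Let $\chi=(\chi_v)_{v\in\Sigma_p}$ be a tuple of characters $\cO_{B_v}^\times\to\F^\times$ agreeing with $\ovl\psi$ on the center. Let $\Sigma_\chi$ be the set of $v$ with $\chi_v\neq\chi_v^{q_v}$. For each finite place $w$, we choose an open subgroup $U_w\subset B_w^\times$ containing $F_w^\times$, a character $\theta_w$ of $U_w$ of order prime to $p$ extending $\psi_w$, and a lifting ring $R_w$.
\begin{itemize}
\item If $v\in\Sigma_p$, then $U_v=\cO_{B_v}^\times F_v^\times$ and $\theta_v$ extends $[\chi_v]$. For $v\in\Sigma_\chi$, the local Jacquet--Langlands and Langlands correspondences attach to $\chi_v$ a tame cuspidal type $\tau_v$, and $R_v$ is the ring of that type. For $v\notin\Sigma_\chi$, the ring $R_v$ parameterizes extensions of $\eta\varepsilon^{-1}$ by $\eta$. Here $\chi_v$ and $\psi$ determine the character $\eta$ up to an unramified quadratic twist, and at most one of the two choices is compatible with $\rhobar_v$, because $\ovl\varepsilon$ is ramified at $v$.
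\item In case (3), we take the minimal level. That is, $U_w=U_0(w^n)F_w^\times$, where $n$ is the least conductor exponent of a twist of $\rhobar_w$. The character $\theta_w$ is the character of a newvector of that twist, twisted back by a character of order prime to $p$. The ring $R_w$ parameterizes minimally ramified lifts.
\item In case (4), $R_w$ parameterizes extensions of $\eta\varepsilon^{-1}$ by $\eta$, for a fixed character $\eta$ of order prime to $p$ compatible with $\rhobar_w$. We take $U_w=B_w^\times$ with the corresponding character.
\item In case (5), $U_w$ is an Iwahori subgroup times the center, and $\theta_w$ and $R_w$ correspond to $\tau_w$.
\end{itemize}
For an automorphic representation with central character $\psi$ and residual representation $\rbar$, the $\theta_w$-eigenspace at $w$ has dimension at most one. It is nonzero exactly when the local Galois representation gives a point of $R_w$.

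For $w\notin\Sigma_\chi$, the ring $R_w$ is formally smooth if it is nonzero. In case (3), see \cite[\S2.4.4]{CHT} and \cite[\S2.1]{Man}. For the rings of extensions, a lift determines its stable line because $\rhobar_w$ is non-scalar, and the cocycles with values in $\varepsilon$ form a free module compatible with base change because $H^2(G_{F_w},\cO(\varepsilon))$ is free.

Let $U$ and $\theta$ be the (restricted) products of the $U_w$ and $\theta_w$. Let $H$ be the $\theta$-eigenspace in $H^1$ of the Shimura curve, or in $H^0$ of the Shimura set, of level $\ker\theta\cap\ker(\psi\circ\Nrd)$ with coefficients in $\cO$, localized at the maximal ideal $\fm$ of $\rbar$. Let $\bT$ be the Hecke algebra acting on $H$. We define $\mu(\chi)$ to be $\dim_\F(H/p)[\fm]$ if $B$ is definite, and half of this if $B$ is indefinite.

By the existence of modular lifts of prescribed types \cite[Th\'eor\`eme 3.2.2]{BD}, we have $\mu(\chi)\neq0$ if and only if $R_v\neq0$ for all $v\in\Sigma_p$. Our main result gives the value.

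\begin{thm}\label{thm:main}
Assume $(1)$--$(5)$, and suppose that $\mu(\chi)\neq0$. Then
\[
\mu(\chi)=\prod_{v\in\Sigma_\chi}\dim_\F H^0(\cK(\rhobar_v,\tau_v),\cL).
\]
\end{thm}

We prepare for the proof by supposing that $B$ is indefinite. For a set $Q$ of Taylor--Wiles primes, let $U_Q\subset U$ be the subgroup with Iwahori level at $Q$. Let $U_Q\to\Delta_Q$ be the usual map to a $p$-group, defined by the ratios of the diagonal entries. Let $X_Q$ be the curve whose level is the intersection of its kernel with the level above. Let $H_Q$ be the $\theta$-eigenspace of $H^1(X_Q,\cO)$, localized at $\fm$ and at the chosen eigenvalues at $Q$.

The Hecke algebra $\bT_Q$ of $H_Q$ is reduced. By \cite{Car94}, it carries a lift $r_Q$ of $\rbar$, and $H_Q\cong M_Q\otimes_{\bT_Q}r_Q$ for a $\bT_Q$-module $M_Q$. As usual, $M_Q$ is free over $\cO[\Delta_Q]$ with coinvariants $M_\emptyset$, since $\fm$ is not Eisenstein and all stabilizers have order prime to $p$ (see \cite[\S4]{Man}).

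\begin{lemma}\label{lemma:dual}
There is a $\bT_Q$-linear isomorphism $M_Q\cong\Hom_{\cO[\Delta_Q]}(M_Q,\cO[\Delta_Q])$.
\end{lemma}
\begin{proof}
Let $g\mapsto\ovl g$ be the canonical involution of $B$. Let $g_0$ be the adelic element which is a uniformizer of $B_v$ for $v\in\Sigma_p$, an Atkin--Lehner element at the split places where the level is not maximal, and $1$ elsewhere. The anti-automorphism $g\mapsto g_0\ovl gg_0^{-1}$ preserves $U_Q$, $\theta$, the map to $\Delta_Q$, and the double cosets generating $\bT_Q$. So the Poincar\'e pairing, twisted by $\psi\circ\Nrd$ and by $g_0$, is a perfect pairing on $H_Q$ for which $\bT_Q$ is self-adjoint.

Since $H_Q\cong M_Q^2$, the Krull--Schmidt theorem gives $M_Q\cong\Hom_\cO(M_Q,\cO)$. This dual is naturally the $\cO[\Delta_Q]$-linear dual.
\end{proof}

In particular, $\mu(\chi)=\dim_\F M_\emptyset/\fm M_\emptyset$. For $v\in\Sigma_\chi$, the lift $r_Q$ makes $M_Q$ an $R_v$-module. So $N_j(M_Q)$ is defined, using the lines of Proposition \ref{prop:defring}. The next result is the geometric input.

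\begin{prop}\label{prop:free}
The module $N_j(M_Q)$ is free over $\cO[\Delta_Q]$, of the same rank as $M_Q$.
\end{prop}
\begin{proof}
Write $K=F_v$. The representation $H_Q$ of $G_K$ is crystalline over $K'$, and its type is a multiple of $\tau_v$. Let $\fM$ be its Kisin module, and let $W(H_Q)\supset W^+(H_Q)$ be as in Lemma \ref{lemma:dictionary}. If $W$ is the universal small lattice over $R_v$, then $M_Q\otimes_{R_v}W$ is a small lattice in $\cM(H_Q)$ over $\cO$. By Lemma \ref{lemma:unique}, it equals $W(H_Q)$.

Up to isogeny, $H_Q$ is a sum of specializations of the universal lift. So $W^+_j(H_Q)/uW_j(H_Q)$ becomes $M_Q\otimes\ell_j$ after inverting $p$. Since $W_j(H_Q)/W_j^+(H_Q)$ has no $p$-torsion, it is $N_j(M_Q)$. Thus $N_j(M_Q)$ is a direct summand of $\fM/u^{1/e'}$ with the same $\cO$-rank as $M_Q$. As $\cO[\Delta_Q]$ is local, it suffices to prove that $\fM/u^{1/e'}$ is projective over $\cO[\Delta_Q]$.

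Choose a finite extension of $K'$ over which $X_Q$ has semistable reduction. The Tate module of its Jacobian has a functorial filtration with toric, abelian, and \'etale graded pieces \cite[IX]{SGA7}. The middle one is the Tate module of an abelian scheme $\mathcal A$. The geometric special fiber of $\mathcal A$ is $\prod_C\mathrm{Jac}(C)$, where $C$ runs over the normalized components of positive genus of the reduction. The monodromy operator identifies the outer graded pieces of the associated filtered $(\varphi,N)$-module \cite{CI}. It vanishes on the direct summand coming from $H_Q$. Hence $H_Q\otimes\varepsilon$ is a $\Delta_Q$-equivariant direct summand of $T_p\mathcal A\otimes\cO$.

By Tate's full faithfulness theorem, the $p$-divisible group of $H_Q\otimes\varepsilon$ is a direct summand of $\mathcal A[p^\infty]\otimes\cO$. So its Dieudonn\'e module over $\ovl\F_p$ is a direct summand of $\bigoplus_CH^1_{\mathrm{cris}}(C)\otimes\cO$. Projectivity is preserved by duality and Frobenius twist, and it descends along faithfully flat extensions. It remains to show that $\Delta_Q$ permutes the curves $C$ freely.

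These curves correspond to the points of the Berkovich space of $X_Q$ whose residue curve has positive genus. Let $B'$ be the definite algebra obtained from $B$ by changing the invariants at $v$ and at the split infinite place. Let $V$ be the kernel of $U_Q^v\to\Delta_Q$, and let $\mathcal T$ be the Bruhat--Tits tree of $\GL_2(K)$, viewed as a topological space. The curve $X_Q$ maps to the Shimura curve of level $B_v^\times V$. By Cherednik's theorem \cite{Var}, the latter is uniformized by the Drinfeld half plane, equivariantly away from $v$. Composing with the retraction of the half plane onto $\mathcal T$ gives a $\Delta_Q$-equivariant map
\[
X_Q^{\mathrm{an}}\to B'^\times\backslash\bigl(\mathcal T\times(B'\otimes_F\A_F^{\infty,v})^\times/V\bigr).
\]
The stabilizer in $\Delta_Q$ of the class of $(x,g)$ is a quotient of the group of elements of $B'^\times/F^\times$ which fix $x$ and lie in $gU_Q^vg^{-1}$. This group is finite of order prime to $p$. So $\Delta_Q$ acts freely on the target, and therefore on the set of curves $C$.
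\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $B$ is indefinite. We apply Taylor--Wiles--Kisin patching \cite{Ki09} to the modules $M_Q$, keeping track of the duality as in \cite[\S4]{Man}. We also keep track of the surjections $M_Q^2\to N_j(M_Q)$. Modulo an open ideal these are finite data, so they can be included in the patching data. We obtain the following objects.
\begin{itemize}
\item A power series ring $S_\infty$ over $\cO$, with augmentation ideal $\mathfrak a$, and an $S_\infty$-algebra $R_\infty$ of the same dimension which is a power series ring over $\widehat\bigotimes_{v\in\Sigma_\chi}R_v$.
\item An $R_\infty$-module $M_\infty$ which is finite free over $S_\infty$, with $M_\infty/\mathfrak a\cong M_\emptyset$ and $M_\infty\cong\Hom_{S_\infty}(M_\infty,S_\infty)$.
\item For each $j$, an $R_\infty$-module quotient $N_{j,\infty}$ of $M_\infty^2$ which is free over $S_\infty$ of the same rank as $M_\infty$, by Proposition \ref{prop:free}. The image of $M_\infty\otimes(\ell_j\cap R_v^2)$ in it is zero, since this holds at each finite level.
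\end{itemize}
Adjoin the same formal variables to all of these. By Proposition \ref{prop:defring}, we may then assume that $R_\infty$ is a ring $R$ as in \S\ref{sec:model}, with $\cK=\prod_v\cK(\rhobar_v,\tau_v)$.

The module $M_\infty$ is nonzero and maximal Cohen--Macaulay. Since $R_\infty$ is a domain with regular generic fiber, $M_\infty$ is faithful and $M_\infty[1/p]$ is locally free of constant rank. This rank is one, because the local eigenspaces have dimension one. The ring $R_\infty$ is finite over $S_\infty$, so $M_\infty\cong\Hom_{R_\infty}(M_\infty,\omega_{R_\infty})$. The surjection
\[
M_\infty\otimes(R_\infty[1/p]^2/\ell_j)\to N_{j,\infty}[1/p]
\]
is a map of torsion-free $S_\infty$-modules of the same rank, and hence is bijective. So $N_j(M_\infty)=N_{j,\infty}$ is maximal Cohen--Macaulay. Theorem \ref{thm:rigid} now gives
\[
M_\emptyset/\fm M_\emptyset=M_\infty\otimes_{R_\infty}\F\cong H^0(\cK,\cL),
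\]
and the theorem follows from the K\"unneth formula.

Suppose next that $B$ is definite. The pairing in Lemma \ref{lemma:dual} shows again that $\mu(\chi)=\dim H/\fm H$. We raise the level as in \cite[\S\S2--4]{RiLevel}. Choose a place $w\nmid p$ at which all the data are unramified and whose Frobenius acts on $\rbar\oplus\ovl\varepsilon$ as a complex conjugation. Then $\rhobar_w=1\oplus\ovl\varepsilon^{-1}$ is non-scalar, $\psi_w$ is trivial, and $q_w+1-T_w\in\fm$. Let $B'$ be obtained from $B$ by changing the invariants at $w$ and at one infinite place. Take the trivial character of $B_w'^\times$ at $w$, and keep the other data. Then (1)--(5) hold for $B'$. Let $H'=M'\otimes r'$ be the corresponding cohomology group.

By Cherednik's theorem, the Shimura curve for $B'$ is a Mumford curve at $w$, and the vertices of its graph form the Shimura set for $B$. Take $\theta$-eigenspaces and localize at $\fm$. The cochain complex of the graph becomes $d:H\to C^1$. Both terms carry perfect pairings, weighted by the orders of stabilizers, which are prime to $p$. The adjoint $d^*$ is surjective because $\fm$ is not Eisenstein, and $d^*d=q_w+1-T_w$. By \cite[IX]{SGA7}, $H'$ is an extension of a Tate twist of $\ker d^*$ by $\coker d$, and its monodromy operator is the natural map $\ker d^*\to\coker d$. The cokernel of this map is
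\[
C^1/(\ker d^*+dH)\cong H/(q_w+1-T_w)H.
\]
Frobenius acts on the two pieces of the extension by scalars whose ratio is congruent to $-1$. So they are its two eigenspaces on $M'\otimes r'$, and each is isomorphic to $M'$. The monodromy operator is then multiplication by a matrix entry of $r'$ on inertia. This entry lies in $\fm$, since $\rbar$ is unramified at $w$. Therefore $H/\fm H\cong M'/\fm M'$, and the indefinite case applies.
\end{proof}

\begin{cor}\label{cor:values}
Assume $(1)$--$(5)$ with $\Sigma_p=\{v\}$. Then the conclusions of Theorem \ref{intro:values} hold for $K=F_v$.
\end{cor}
\begin{proof}
Combine Theorem \ref{thm:main} with Proposition \ref{prop:values}. If $\rhobar_v$ is unramified, then it has lifts of each type $\tau_T$ by Proposition \ref{prop:defring}. An unramified twist gives them the required determinant. So the two characters attached to $\tau_T$ are weights. No weight with $\chi=\chi^q$ occurs, since $\ovl\varepsilon$ is ramified at $v$.
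\end{proof}

For example, let $F$ be real quadratic, and let $p\geq7$, $p\neq23$, be inert in $F$. Let $B$ be ramified at $p$ and at one real place. Let $\rbar$ be the restriction to $G_F$ of the mod $p$ representation of the weight one newform of level $23$. It has image $S_3$, it is unramified at $p$, and it is reducible at the places above $23$. So (1)--(5) hold. Then $\rbar$ has exactly four weights, and each has multiplicity two.

\begin{cor}\label{cor:hecke}
In the setting of Theorem \ref{thm:main}, the Cohen--Macaulay type of $\bT$ is $\prod_{v\in\Sigma_\chi}\dim H^0(\cK(\rhobar_v,\tau_v),\cL^2)$. In particular, $\bT$ is Gorenstein if and only if $\mu(\chi)=1$.
\end{cor}
\begin{proof}
The construction of $R_\infty$ and $M_\infty$ applies to definite $B$ as well. Since $R_\infty$ is Cohen--Macaulay, it is free over $S_\infty$, and $R_\infty/\mathfrak a$ is $\cO$-flat. The surjection $R_\infty/\mathfrak a\to\bT$ is bijective after inverting $p$, because $M_\infty[1/p]$ is locally free of rank one. Hence it is an isomorphism, and $\bT$ has the same type as $R_\infty$. By Proposition \ref{prop:model}, this is $\dim H^0(\cK,\cL^2)$.

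Finally, $H^0(\cK,\cO_\cK)=\F$. So each of $H^0(\cK,\cL)$ and $H^0(\cK,\cL^2)$ has dimension one exactly when all the lines $\ell_j$ with $s_j>0$ are constant on $\cK$.
\end{proof}

\begin{thebibliography}{CEGS}

\bibitem[Bao]{Bao} C.~Bao, \emph{Applications of patching the coherent cohomology of modular curves}, arXiv:2604.12830.

\bibitem[Br]{Br} C.~Breuil, \emph{Integral $p$-adic Hodge theory}, Algebraic geometry 2000, Azumino, Adv. Stud. Pure Math. 36, 2002.

\bibitem[BD]{BD} C.~Breuil and F.~Diamond, \emph{Formes modulaires de Hilbert modulo $p$ et valeurs d'extensions entre caract\`eres galoisiens}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[CEGS]{CEGS} A.~Caraiani, M.~Emerton, T.~Gee, and D.~Savitt, \emph{Local geometry of moduli stacks of two-dimensional Galois representations}, arXiv:2207.14337.

\bibitem[Ca1]{Car86} H.~Carayol, \emph{Sur les repr\'esentations $l$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

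\bibitem[Ca2]{Car94} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165, 1994.

\bibitem[CDM]{CDM} X.~Caruso, A.~David, and A.~M\'ezard, \emph{Vari\'et\'es de Kisin stratifi\'ees et d\'eformations potentiellement Barsotti--Tate}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[CW]{CW} Y.~Chen and H.~Wang, \emph{On the quaternionic Serre weights}, arXiv:2307.15364.

\bibitem[CHT]{CHT} L.~Clozel, M.~Harris, and R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem[CI]{CI} R.~Coleman and A.~Iovita, \emph{The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. 97 (1999).

\bibitem[DL]{DL} A.~Dotto and B.~V.~Le Hung, \emph{Gelfand--Kirillov dimension and mod $p$ cohomology for inner forms of $\GL_2$}, arXiv:2604.15164.

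\bibitem[EGH]{EGH} M.~Emerton, T.~Gee, and E.~Hellmann, \emph{An introduction to the categorical $p$-adic Langlands program}, arXiv:2210.01404.

\bibitem[EGS]{EGS} M.~Emerton, T.~Gee, and D.~Savitt, \emph{Lattices in the cohomology of Shimura curves}, Invent. Math. 200 (2015).

\bibitem[GS]{GS} T.~Gee and D.~Savitt, \emph{Serre weights for quaternion algebras}, Compos. Math. 147 (2011).

\bibitem[HW]{HW} Y.~Hu and H.~Wang, \emph{On some mod $p$ representations of quaternion algebra over $\Q_p$}, Compos. Math. 160 (2024).

\bibitem[KS]{KS} K.~Kansal and B.~Savoie, \emph{Non-generic components of the Emerton--Gee stack for $\GL_2$}, arXiv:2407.07883.

\bibitem[Kh]{Kh} C.~Khare, \emph{A local analysis of congruences in the $(p,p)$ case, Part II}, Invent. Math. 143 (2001).

\bibitem[Ki1]{Ki06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, Algebraic geometry and number theory, Progr. Math. 253, 2006.

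\bibitem[Ki2]{Ki09} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem[Le]{Le} D.~Le, \emph{Multiplicity one for wildly ramified representations}, Algebra Number Theory 13 (2019).

\bibitem[LMM]{LMM} B.~V.~Le Hung, A.~M\'ezard, and S.~Morra, \emph{Local model theory for non-generic tame potentially Barsotti--Tate deformation rings}, arXiv:2311.16617.

\bibitem[Li]{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).

\bibitem[Ma]{Man} J.~Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).

\bibitem[Ri1]{RiMult} K.~Ribet, \emph{Multiplicities of Galois representations in Jacobians of Shimura curves}, Israel Math. Conf. Proc. 3, 1990.

\bibitem[Ri2]{RiLevel} K.~Ribet, \emph{On modular representations of $\mathrm{Gal}(\ovl\Q/\Q)$ arising from modular forms}, Invent. Math. 100 (1990).

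\bibitem[Sa]{Sai} T.~Saito, \emph{Hilbert modular forms and $p$-adic Hodge theory}, Compos. Math. 145 (2009).

\bibitem[SGA2]{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, 1972.

\bibitem[Sn]{Sn} A.~Snowden, \emph{Singularities of ordinary deformation rings}, Math. Z. 288 (2018).

\bibitem[Va]{Var} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties II}, J. Differential Geom. 49 (1998).

\end{thebibliography}

\end{document}
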